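\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}

\newcommand{\Q}{{\bf Q}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\F}{{\bf F}}
\newcommand{\C}{{\bf C}}
\newcommand{\R}{{\bf R}}
\newcommand{\A}{{\bf A}}
\newcommand{\cO}{{\cal O}}
\newcommand{\m}{{\mathfrak m}}
\newcommand{\rb}{\overline{\rho}}
\newcommand{\Xb}{\overline{X}}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\St}{{\sf St}}
\newcommand{\Symm}{{\sf Symm}}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\epf}{\hfill$\Box$\vspace{3mm}}
\newcommand{\bib}[1]{\vspace{2mm}\noindent [#1]\ }

\title{Ihara's lemma in all degrees and Hasse invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $p$ be an odd prime number. Ihara's lemma, from which Edixhoven and
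Khare obtained a substitute for the Hasse invariant in group cohomology,
is a vanishing theorem for the first cohomology of an $S$-arithmetic
group. We prove the corresponding theorem in all degrees. For every
quaternion algebra over a totally real field, split at $d$ real places,
and every finite set $S$ of split primes, the non-Eisenstein mod~$p$
cohomology of the $S$-arithmetic congruence groups lies in degree $d+|S|$.
There is no large image hypothesis, and $S$ may contain primes above~$p$.
This gives Ihara's lemma for Hilbert and quaternionic Shimura varieties of
any dimension, at any number of primes at once. It also shows that the
cohomological Hasse invariants at the primes above $p$ form a regular
sequence.

\medskip\noindent Mathematics Subject Classification: 11F33, 11F41, 11F75
\end{abstract}

\section{The problem}

Let $p$ be an odd prime number. For a level $N$ and a prime $s$ not
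dividing it, Ihara's lemma (see [I] and [R]) says that the degeneracy map
$$
\alpha\colon H^1(\Gamma_1(N),\F_p)^2\longrightarrow
H^1(\Gamma_1(N)\cap\Gamma_0(s),\F_p)
$$
is injective away from Eisenstein classes. It is the usual source of
congruences between forms of different levels. Edixhoven and Khare [EK]
found that for $s=p\geq5$ it also gives congruences between different
weights: one component of $\alpha$ embeds weight $2$ in weight $p+1$, as
multiplication by the Hasse invariant does.

The kernel of $\alpha$ is $H^1(\Delta,\F_p)$ for a congruence subgroup
$\Delta$ of $SL_2(\Z[1/s])$, and one controls it by the congruence subgroup
property [S]. This works in degree one only, and there are two reasons to
want more. First, Hilbert modular forms over a field $F$ of degree $d$
live in $H^d$, where the kernel of $\alpha$ is governed by $H^d$ of
congruence subgroups of $SL_2(\cO_F[1/s])$. (In [EK, \S4] this is avoided by
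passing to a definite quaternion algebra.) Second, higher degrees appear
even over $\Q$ as soon as several primes are used together. Whether the
classes that are old at $s$ or at $s'$ span a saturated lattice is a
question about $H^2$ of congruence subgroups of $SL_2(\Z[1/ss'])$. This
point of view is taken, over imaginary quadratic fields, by Calegari and
Venkatesh [CV].

So let $B$ be a quaternion algebra over a totally real field, split at
$d$ real places, and let us invert $n$ primes at which $B$ is split. With
complex coefficients, the cuspidal cohomology of the resulting groups lies
in degree $d+n$ (see [BFG]). Our aim is to prove the same thing mod~$p$:
\emph{the part of the cohomology that belongs to an irreducible Galois
representation $\rb$ vanishes outside degree $d+n$}. This is Theorem~1. It
holds for all $d$ and $n$ and all levels, and $p$ may be ramified in the
field and in the algebra.

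Here is what was known. For $n=0$ the statement was proved by Caraiani and
Tamiozzo [CT] when $\rb$ has non-solvable image; they formulate the general
case, for Hilbert modular varieties, as a conjecture. The case $n=1$ is
Ihara's lemma, and for $d=0$ it follows from strong approximation. For
Shimura curves it was proved by Diamond and Taylor [DT] over $\Q$, under
conditions at $p$, and by Manning and Shotton [MS] when the image of $\rb$
contains $SL_2(\F_p)$, with a further condition for $p=5$. For Hilbert
modular varieties it was proved by Dimitrov [D] when the image is large and
$p$ is prime to the level and large compared with the weight. See [Y] for
an analogue on unitary groups. For $n\geq2$ we know of no earlier general
result, even for $SL_2$ over~$\Q$.

The idea is to move a failure of the theorem from the given primes, about
which we know nothing, to an auxiliary prime $v$ of our choice. By
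induction on $d$, the supersingular locus at $v$ has no cohomology in low
degrees. It follows that, below degree $d+n$, an eigenvector of the partial
Frobenius at $v$ is the same thing as an element of the kernel of $\alpha$
at~$v$. But that kernel depends only on $v$, whereas the partial Frobenius
depends on a place of $\Qb$ above~$v$. We find two such places for which
the difference of the two operators is invertible.

The comparison of two quaternion algebras through an auxiliary prime goes
back to Ribet [R1], and is also the starting point of [MS], where it is
combined with patching. Playing a scalar Frobenius against irreducibility
is Mazur's principle. Our use of partial Frobenius operators follows
Nekov\'a\v{r} [N], and induction over the strata of Tian and Xiao [TX],
combined with Artin vanishing, is used in~[CT].

Section~2 contains the precise statement. In Section~3 we reduce modulo
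the auxiliary prime, in Section~4 we compare two Frobenius operators, and
in Section~5 we carry out the induction. In Section~6 we return to Ihara's
lemma and to Hasse invariants.

\section{$S$-arithmetic groups}

Let $F$ be a totally real field, $\A$ its ring of finite adeles, and $B$ a
quaternion algebra over $F$, possibly $M_2(F)$. Let $J$ be the set of real
places at which $B$ is split, $d=|J|$ and $G=B^*$. For an open compact
subgroup $K=\prod K_w$ of $G(\A)$ we put
$$
X_K=G(F)\backslash\big((\C-\R)^J\times G(\A)/K\big).
$$
This variety has dimension $d$, and it is proper unless $B=M_2(F)$.

Let $S$ be a set of $n$ finite places $s$ at which $B$ is split and
$K_s=GL_2(\cO_s)$. We always take the part $K^S$ of $K$ outside $S$ small
enough for all stabilisers in $G(F)$ to be central. Let $I_s\subset K_s$ be
the Iwahori subgroup, and put
$$
\omega_s=\begin{pmatrix}0&1\\ \varpi_s&0\end{pmatrix},\qquad
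K'_s=\omega_sK_s\omega_s^{-1}.
$$
The group $G^0_s\subset GL_2(F_s)$ of matrices with unit determinant acts
on the Bruhat--Tits tree ${\cal T}_s$. An edge is a fundamental domain,
with stabiliser $I_s$, and its ends have stabilisers $K_s$ and $K'_s$. Put
$$
Y=G(F)\backslash\Big((\C-\R)^J\times\prod_{s\in S}{\cal T}_s\times
G(\A)\big/K^S\prod_{s\in S}G_s^0\Big).
$$
The components of $Y$ are classifying spaces of $S$-arithmetic congruence
groups, taken modulo their centres. For $B=M_2(F)$ these groups are
commensurable with $PSL_2(\cO_F[1/S])$.

A face $e$ of the cube $[0,1]^S$ amounts to a choice of one of $K_s$,
$K'_s$, $I_s$ for each $s$. Together with $K^S$ it defines a level $K_e$.
The space $Y$ is glued from the $X_{K_e}\times e$. In other words its
cohomology is the cohomology of the diagram of varieties $(X_{K_e})_e$, and
there is a spectral sequence
\begin{equation}\label{ss}
E_1^{a,b}=\bigoplus_{\dim e=a}H^b(X_{K_e},V)\ \Longrightarrow\ H^{a+b}(Y,V),
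\end{equation}
whose first differentials are made of degeneracy maps.

The coefficients are as follows. Let $E$ be a finite extension of $\Q_p$,
which we enlarge when needed, with ring of integers $\cO$, uniformiser
$\varpi$ and residue field~$k$. Then $V$ is any finitely generated
$\cO$-module on which $K^S$ acts continuously through finitely many of its
factors, with $F^*\cap K$ acting trivially.

We fix a continuous, totally odd, absolutely irreducible representation
$\rb\colon G_F\to GL_2(k)$. For almost all places $w$ we have the Hecke
operator $T_w$ and the operator $R_w$ given by a central uniformiser. Let
$q_w$ be the norm of $w$; Frobenius elements are geometric. For a Hecke
module $M$ of finite type over $\cO$, we write $M_\m$ for the largest
summand on which
$$
T_w-{\rm tr}\,\rb({\rm Frob}_w)\qquad\mbox{and}\qquad
q_wR_w-\det\rb({\rm Frob}_w)
$$
are topologically nilpotent for almost all $w$. It is the localisation at
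the maximal ideal of $\rb$ in the Hecke algebra outside a large enough
finite set of places. In particular $M\mapsto M_\m$ is exact.

\begin{theorem}
Let $p$ be odd. For all $F$, $B$, $S$, $K$, $V$ and $\rb$ as above,
$$
H^j(Y,V)_\m=0\qquad\mbox{for }j\neq d+n.
$$
If $V$ is free over $\cO$, then so is $H^{d+n}(Y,V)_\m$.
\end{theorem}

From now on $F$ is fixed. Let $A(d,n)$ be the following assertion: for all
$B$ split at $d$ real places, all $S$ with $n$ elements, and all $K$ and
$\rb$, we have $H^j(Y,k)_\m=0$ for $j<d+n$. By the Hochschild--Serre
spectral sequence we may shrink $K^S$ when proving it. The assertion
$A(0,0)$ is empty. Also $A(1,0)$ holds, because for $d\geq1$ the group
$G(\A)$ acts on connected components through the reduced norm, so that
$H^0$ is Eisenstein.

\begin{lemma}
If $A(d,0)$ and $A(d,n)$ hold, then Theorem~1 holds for this $d$ and
this~$n$. If $A(d,0)$ holds and $K_1\subset K$, then
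$H^d(X_K,k)_\m\to H^d(X_{K_1},k)_\m$ is injective.
\end{lemma}

\pf Suppose first that $\varpi V=0$. Then $V$ becomes constant on a finite
Galois cover of $Y$ obtained by shrinking $K^S$, and Hochschild--Serre gives
the vanishing for $j<d+n$. The same spectral sequence gives the last
assertion of the lemma.

By Poincar\'e duality, $H^j(X_K,V)_\m$ is dual to the localisation of
$H_c^{2d-j}(X_K,V^\vee)$ at the ideal of a twist of $\rb^\vee$. We may drop
the supports, as the cohomology of the boundary is Eisenstein (see [CT,
\S2.3] for constant coefficients, and use Hochschild--Serre again). So
$H^j(X_K,V)_\m=0$ for $j>d$, and (\ref{ss}) gives $H^j(Y,V)_\m=0$ for
$j>d+n$. The statements for general $V$ follow by d\'evissage and from the
long exact sequence for multiplication by~$\varpi$. \epf

\section{Reduction at an auxiliary prime}

In this section and the next, $d\geq1$. Let $\Qb\subset\C$ be the field of
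algebraic numbers. We view $F$ as a subfield of $\Qb$ by means of an
element $\tau_0$ of $J$, and we let $\widetilde F$ be its Galois closure.
It contains the reflex field of $X=X_K$.

Let $\ell\neq p$ be an odd prime that is totally split in $F$, prime to $S$,
and such that $B$, $K$, $V$ and $\rb$ are unramified above it. Let
$\iota\colon\Qb\to\Qb_\ell$ be an embedding. It determines a Frobenius
element $g\in G_{\widetilde F}$, up to inertia. For each $\tau\in J$ it
determines the place $v(\tau)$ of $F$ induced by $\iota\tau$. Through
$\iota$, the variety $X$ has a smooth canonical model over $\Z_\ell$, with
special fibre $\Xb$. (We shrink $K^S$ beforehand, so that the models are
schemes.) We need three standard facts. They are compatible with changes
of level away from $\ell$, and with the action of $G(\A)$ away from~$\ell$.

\begin{enumerate}
\item[(a)] The partial Hasse invariants cut out smooth proper divisors
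$Z_\tau\subset\Xb$, for $\tau\in J$, whose union $D$ has normal crossings.
For $\emptyset\neq J'\subset J$, let $B_{J'}$ be the quaternion algebra
obtained from $B$ by adding ramification at all $\tau\in J'$ and at the
corresponding $v(\tau)$. Over $\overline{\F}_\ell$, the intersection
$Z_{J'}$ of the $Z_\tau$ with $\tau\in J'$ is the special fibre of a smooth
proper model of the Shimura variety of $B_{J'}$, with maximal level above
$\ell$ and the same level elsewhere ([TX, Theorem~5.2]; this is classical
for $F=\Q$). The complement of $D$ is affine, provided that for $B=M_2(F)$
we take it in the minimal compactification.

\item[(b)] Let $\tau\in J$ and $v=v(\tau)$, and let $X_0$ be the variety
with Iwahori level at~$v$. It has a semistable model, to which $\omega_v$
extends. The degeneracy maps $\pi_1$ and $\pi_2=\pi_1\omega_v$ from $X_0$
to $X$ extend to finite flat maps. On special fibres $\pi_1$ has a section
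$i_1$, and $\Xb_0$ is the union of the images of $i_1$ and of
$i_2=\omega_vi_1$. These meet transversally along $i_1(Z_\tau)$. The
\emph{partial Frobenius} $\varphi_\tau=\pi_2i_1$ is radicial of
degree~$\ell$.

\item[(c)] The $\varphi_\tau$ commute. Their product is
$\psi\circ{\rm Fr}$, where ${\rm Fr}$ is the Frobenius endomorphism of $\Xb$
over $\F_\ell$ and $\psi$ is an automorphism of $\Xb$ of finite order.
\end{enumerate}

Let us recall where (b), (c) and the affineness come from (see [C], [N,
Appendix], [CT, \S3] and [Mi]). Take a CM extension of $F$ in which the
places above $\ell$ split. It gives a unitary Shimura variety of PEL type
with the same connected components as~$X$. Up to Morita equivalence and
duality, the universal $\ell$-divisible group is a product of \'etale groups
and of groups ${\cal G}_\tau$, for $\tau\in J$, of height two and dimension
one. By Serre--Tate theory the local picture is that of a product of $d$
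modular curves. The divisor $Z_\tau$ is the locus where ${\cal G}_\tau$ is
supersingular. It is a union of Newton strata, so it does not depend on
the CM extension. The divisor $D$ is the zero locus of the Hasse
invariant, a section of an ample bundle. The variety $X_0$ classifies
subgroups of order $\ell$ of ${\cal G}_\tau$, the section $i_1$ picks the
kernel of Frobenius, and $\varphi_\tau$ divides by it.

If one views $\pi_2$ and $\varphi_\tau$ as maps to the variety of level
$\omega_vK\omega_v^{-1}$, these are statements about connected components,
so they carry over to~$X$. If $X$ is proper, then $\psi$ has finite order
because it is defined over $\F_\ell$ and preserves the canonical bundle,
which is ample. In the Hilbert case the moduli description shows that
$\psi$ is given by an element of the centre.

\vspace{3mm}

The cohomology of $X$ is that of $\Xb$ (always taken over
$\overline{\F}_\ell$), with $g$ acting as ${\rm Fr}^*$. The cohomology of
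$X_0$ is that of $\Xb_0$ with coefficients in the nearby cycles. In the
Hilbert case we refer to [LS] for this. We write $\Phi_\tau=\varphi_\tau^*$.
We have
\begin{equation}\label{four}
\pi_1i_1=1,\qquad \pi_2i_1=\pi_1i_2=\varphi_\tau,\qquad \pi_2i_2=\omega_v^2,
\end{equation}
and $\omega_v^2$ induces $R_v$. So $T_v=\pi_{1*}\pi_2^*$ is equal to
$\varphi_\tau^*+\varphi_{\tau*}R_v$. As
$\varphi_{\tau*}\varphi_\tau^*=\ell$, we get the congruence relation
\begin{equation}\label{ES}
\Phi_\tau^2-T_v\Phi_\tau+\ell R_v=0\qquad(v=v(\tau)).
\end{equation}
The operator $\Phi_\tau$ is invertible and commutes with $R_v$, hence also
with~$T_v$.

The maps in the diagram $(X_{K_e})_e$ are finite \'etale on the integral
models, so all this applies to the diagram as a whole. If $W$ is one of
$X$, $X_0$, $\Xb$, $\Xb_0$, $Z_{J'}$, $D$, we write $H^j_S(W)$ for the
$\m$-part of the cohomology of the diagram $(W_{K_e})_e$ with coefficients
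in~$k$. Thus $H^j_S(\Xb)=H^j_S(X)=H^j(Y,k)_\m$.

We now put $v=v(\tau_0)$ and $\Phi=\Phi_{\tau_0}$. Let $F_1$ be the smallest
Galois extension of $\Q$ that contains $\mu_p$ and the extension of $F$ cut
out by~$\rb$. Let $c\in G_{\widetilde F}$ be complex conjugation. We call
$\iota$ \emph{good} if $g$ and $c$ have the same restriction to~$F_1$.

\begin{lemma}
Assume $A(d-1,n)$, and let $j<d+n$.
\begin{enumerate}
\item[{\rm(i)}] Let $x\in H^j_S(X)$ satisfy $R_vx=x$, and let
$\lambda=\pm1$. Then $\Phi x=\lambda x$ if and only if
$\pi_2^*x=\lambda\pi_1^*x$ in $H^j_S(X_0)$.
\item[{\rm(ii)}] Suppose that $H^j_S(X)\neq0$. If $\iota$ is good and $\ell$
is large enough, then there are $x\neq0$ and $\lambda=\pm1$ with $R_vx=x$
and $\Phi x=\lambda x$.
\end{enumerate}
\end{lemma}

\pf Put $Z=Z_{\tau_0}$. By (a) and $A(d-1,n)$ we have
$H_S^{j-1}(Z)=H_S^{j-2}(Z)=0$. By (b) the sheaves of nearby cycles on $\Xb_0$
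are $k$ in degree $0$ and $k_Z(-1)$ in degree $1$, and there are no others.
This, and the covering of $\Xb_0$ by two copies of $\Xb$, give exact
sequences
$$
H_S^{j-2}(Z)(-1)\to H^j_S(\Xb_0)\to H^j_S(X_0),\qquad
H_S^{j-1}(Z)\to H^j_S(\Xb_0)\to H^j_S(\Xb)^2 .
$$
So both maps out of $H^j_S(\Xb_0)$ are injective. Consider the class
$\pi_2^*x-\lambda\pi_1^*x$ in $H^j_S(\Xb_0)$. Its first image is the class
with the same name in $H^j_S(X_0)$. By (\ref{four}) its second image is
$$
(\Phi x-\lambda x,\ R_vx-\lambda\Phi x)=
\big(\Phi x-\lambda x,\ -\lambda(\Phi x-\lambda x)\big).
$$
This proves (i).

If $\iota$ is good, then $\ell\equiv-1$ mod $p$, and $\rb({\rm Frob}_v)$ has
trace $0$ and determinant~$-1$. So for $\ell$ large the commuting operators
$T_v$ and $R_v-1$ are nilpotent on $H^j_S(X)$. Their common kernel is
non-zero and stable under $\Phi$, and on it (\ref{ES}) reads $\Phi^2=1$.
This proves~(ii). \epf

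\section{Two partial Frobenius operators}

If $\iota$ and $\iota'$ agree on $F$, they define the same place $v$, and two
operators $\Phi$ and $\Phi'$ on the same Betti cohomology. For $d=1$ these
are essentially two conjugate elements of the Galois group. For $d>1$ they
are not, and the Galois action does not replace them, because a tensor
product of conjugates of $\rb$ may have one-dimensional constituents. We
will compute them in characteristic zero, after a change of weight.

\begin{lemma}
Assume $A(d,0)$, and let $B$, $S$, $K$ and $\rb$ be given. For infinitely
many $\ell$ there are a good embedding $\iota$, and an embedding $\iota'$
that agrees with it on $F$, such that $\Phi-\Phi'$ is bijective on
$H^j_S(X)$ for all~$j$.
\end{lemma}

\pf \emph{Step 1: two complex conjugations.} The matrix $\rb(c)$ has two
eigenlines, with eigenvalues $1$ and $-1$. Their stabilisers in $G_F$ are
proper subgroups, and no group is a union of two proper subgroups. So some
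$\sigma\in G_F$ moves both lines. Put $c'=\sigma c\sigma^{-1}$. Then
\begin{equation}\label{inv}
\rb(c)-\rb(c')\ \mbox{ is invertible.}
\end{equation}
Indeed, if $cy=c'y$, then for each sign the vector $y\pm cy$ lies in the
$\pm1$ eigenline of both $c$ and $c'$. Hence $y\pm cy=0$, and $y=0$.

\vspace{2mm}\noindent\emph{Step 2: a change of weight.} Choose distinct
positive integers $m_\tau$, one for each embedding $\tau$ of $F$ in $E$. Let
$V_0$ be a lattice in the representation
$\bigotimes_\tau\Symm^{2m_\tau}\otimes\det^{-m_\tau}$ of $G(F\otimes\Q_p)$.

We also need a character, whose purpose is to exclude CM forms. The
representation $\rb$ is induced from at most three quadratic extensions of
$F$. If there are three they lie in a biquadratic extension, so at most two
of them are CM. Fix a place $u$ above $p$. As $F_u$ has three quadratic
extensions, one of them, say $N$, is not a completion of any of these CM
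fields. Embed $N$ in $B_u$, and let $\mathfrak P$ be the radical of the
hereditary order normalised by $N^*$. Take $b\in N$ of trace zero that
generates $\mathfrak P^{-r}$, with $r$ large. Let $\eta$ be a non-trivial
additive character of the residue field at $u$, and put
$$
\theta(1+y)=\eta({\rm trd}(by))\qquad(y\in\mathfrak P^r).
$$
This character of $1+\mathfrak P^r$ has order $p$ and is trivial on central
elements. As $p$ is odd, $b$ defines a simple stratum. By [BH, \S\S14--20,
34, 54--56], an irreducible representation of $B_u^*$ containing
$\theta^{\pm1}$ has a parameter induced from a character $\xi$ of $N^*$
whose quotient by its conjugate is wildly ramified. This quotient has
order greater than two. So the parameter is irreducible, and is induced
from no quadratic extension other than~$N$.

Choose $K_1$ contained in all the $K_e$, with component $1+\mathfrak P^r$ at
$u$, and so small that it preserves $V_0$ and acts trivially on
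$V_0/\varpi$. Put
$$
V=V_0\otimes\theta,\qquad M=H^d(X_{K_1},V)_\m .
$$
The local system $V/\varpi$ is constant. By Lemma~1 the module $M$ is free,
$M/\varpi$ is a sum of copies of $H^d(X_{K_1},k)_\m$, and each
$H^d(X_{K_e},k)_\m$ embeds in the latter. Also, by Lemma~1 and (\ref{ss}),
the $H^j_S(X)$ are the cohomology groups of a complex made of the
$H^d(X_{K_e},k)_\m$. All this is compatible with $\Phi$ and $\Phi'$. So it
is enough to make $\Phi-\Phi'$ invertible on~$M$.

\vspace{2mm}\noindent\emph{Step 3: the Galois action.} We have
$M\otimes E=\bigoplus M_\pi$, where $\pi$ runs through a finite set of
cuspidal representations of weight $(2m_\tau+2)_\tau$. The Galois
representation $\rho_\pi$, normalised so that ${\rm Frob}_w$ has trace $T_w$
and determinant $q_wR_w$, reduces to~$\rb$. For $\tau\colon F\to\Qb$ let
$\rho_\pi^\tau$ be the corresponding representation of $G_{\tau F}$,
restricted to $G_{\widetilde F}$. By [BL] and [Re] (see also [N]), the
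$G_{\widetilde F}$-module $M_\pi$ is a sum of copies of a module $W_\pi$ with
the same semisimplification as
\begin{equation}\label{tensor}
\chi\otimes\bigotimes_{\tau\in J}\rho_\pi^\tau ,
\end{equation}
for some character $\chi$.

We claim that the image of $G_{\widetilde F}$ in $\prod_\tau PGL_2$ under the
$\rho_\pi^\tau$ is Zariski dense, the product being over \emph{all}
$\tau\colon F\to\Qb$. Suppose that $\rho_\pi$, and hence $\pi$, is induced
from a quadratic extension $L$. Then $L$ is CM, because $\pi$ is discrete
series at infinity, and $\rb$ is induced from~$L$. By Step~2 we have
$L\otimes_FF_u\cong N$, contrary to the choice of~$N$. So $\rho_\pi$ is
irreducible and not induced. Its two Hodge--Tate weights at the embedding
$\tau$ differ by $2m_\tau+1$ (see [Sk]), so its projective image is infinite.
Hence the image is dense in each factor. As the $m_\tau$ are distinct, the
Hodge--Tate weights also show that the adjoint representations of the
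$\rho_\pi^\tau$ are pairwise non-isomorphic. The group $PGL_2$ is simple and
all its automorphisms are inner, so the claim follows from Goursat's lemma.
In particular (\ref{tensor}) is irreducible, and we identify $W_\pi$ with~it.

\vspace{2mm}\noindent\emph{Step 4: the choice of $\ell$.} For $g\in cG_{F_1}$
the eigenvalues $a_\tau$, $b_\tau$ of $\rho_\pi^\tau(g)$ reduce to $1$ and $-1$,
so they lie in~$E$. Call $g$ \emph{generic} if, for each $\pi$, none of the
products
$$
\prod_\tau(b_\tau/a_\tau)^{\nu_\tau},\qquad
\nu_\tau\in\{-2,-1,0,1,2\}\mbox{ not all zero},
$$
is a root of unity. The field $E$ has only finitely many roots of unity.
So, for each $\pi$, the elements of $cG_{F_1}$ that fail this test form a
closed set, which maps into a proper subvariety of $\prod_\tau PGL_2$. By
Step~3 every coset of an open subgroup of $G_{\widetilde F}$ has Zariski dense
image, so this set has empty interior. Hence the generic elements form a
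non-empty open set. By Chebotarev's theorem there are, for infinitely many
$\ell$, good embeddings $\iota$ whose Frobenius $g$ is generic.

Put $\iota'=\iota\sigma^{-1}$. It agrees with $\iota$ on $F$, and its
Frobenius is $g'=\sigma g\sigma^{-1}$. The matrix $\rho_\pi^\tau(g')$ is
conjugate to $\rho_\pi^{\sigma^{-1}\tau}(g)$, so $g'$ passes the same test.

\vspace{2mm}\noindent\emph{Step 5: the partial Frobenius operators.} We
show that $\Phi_\tau$ acts on each copy of $W_\pi$ as $\rho_\pi^\tau(g)$ in the
factor $\tau$, and as the identity in the other factors.

A power of $\psi$ is the identity on $\Xb_{K_1}$. That power acts on the
local system $V\otimes E$, which is absolutely irreducible on each connected
component, so it acts there by a scalar. These scalars are all equal,
because $\psi$ commutes with the Hecke correspondences away from $\ell$, and
they permute the components transitively. So a power of $\psi^*$ is a scalar
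on~$M$.

The operators $g$ and $\Phi_\tau$ preserve $M_\pi$ and commute. They are
diagonalisable, by (\ref{tensor}) and (\ref{ES}). Let $y$ be a common
eigenvector. There are $\varepsilon$ and $\delta$ in $\{0,1\}^J$ such that
$$
gy=\chi(g)\prod_{\tau\in J}a_\tau(b_\tau/a_\tau)^{\varepsilon_\tau}\cdot y,
\qquad
\Phi_\tau y=a_\tau(b_\tau/a_\tau)^{\delta_\tau}\,y ,
$$
and they are unique as $g$ is generic. By (c), $\psi^*$ multiplies $y$ by
$\chi(g)^{-1}\prod(b_\tau/a_\tau)^{\delta_\tau-\varepsilon_\tau}$. Any two
eigenvalues of $\psi^*$ differ by a root of unity. As $g$ is generic, the
vector $\delta-\varepsilon$ is therefore the same for all~$y$. Taking $y$ with
$\varepsilon=(0,\ldots,0)$ shows that its entries are $\geq0$, and taking $y$
with $\varepsilon=(1,\ldots,1)$ shows that they are $\leq0$. So
$\delta=\varepsilon$ for all $y$, which is what we wanted.

The same holds for $\iota'$ and $g'$. Hence $\Phi-\Phi'$ acts on each copy of
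$W_\pi$ as $\rho_\pi(g)-\rho_\pi(g')$ in the factor~$\tau_0$. This matrix
reduces to $\rb(c)-\rb(c')$. By (\ref{inv}) the determinant of $\Phi-\Phi'$ on
$M$ is a unit. \epf

\section{The solution to the problem}

The induction has three kinds of step. The main one is now short.

\begin{lemma}
Let $d\geq1$. Then $A(d,0)$ and $A(d-1,n)$ imply $A(d,n)$.
\end{lemma}

\pf Suppose that $H^j_S(X)\neq0$ for some $j<d+n$. Take $\ell$ large, and
$\iota$ and $\iota'$, as in Lemma~3. Lemma~2(ii) gives $x\neq0$ with $R_vx=x$
and $\Phi x=\lambda x$. By Lemma~2(i) we have $\pi_2^*x=\lambda\pi_1^*x$. This
is an equation in Betti cohomology, which involves $v$ but not~$\iota$. So
Lemma~2(i), applied to $\iota'$, gives $\Phi'x=\lambda x$. Thus
$(\Phi-\Phi')x=0$, against Lemma~3. \epf

The next step obtains the case $n=0$ from Ihara's lemma in lower dimensions.

\begin{lemma}
Let $d\geq2$. If $A(d',0)$ and $A(d',1)$ hold for all $d'<d$, then $A(d,0)$
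holds.
\end{lemma}

\pf Suppose that $H^j(X,k)_\m\neq0$ for some $j<d$. Lemma~2, with $S$ empty,
gives a place $v$ and a class $x\neq0$ with $\pi_2^*x=\lambda\pi_1^*x$, for the
degeneracy maps at~$v$. We now put $S=\{v\}$, and reduce modulo a
\emph{different} auxiliary prime.

Let $h\colon\Xb\to\Xb^*$ be the minimal compactification (the identity if $X$
is proper). The complex $Rh_*k[d]$ lies in perverse degrees $\geq0$, and
$\Xb^*-D$ is affine. By Artin's theorem [BBD, \S4.1] we have
$H^j_c(\Xb^*-D,Rh_*k)=0$. So the restriction of $x$ to $D$ is non-zero. It
satisfies the same equation as $x$, so the degeneracy map at $v$ is not
injective on $H^j(D,k)^2_\m$. The kernel of this map is a quotient of
$H^j_S(D)$. Therefore $H^j_S(D)\neq0$.

On the other hand, the covering of $D$ by the $Z_\tau$ gives a spectral
sequence
$$
E_1^{a,b}=\bigoplus_{|J'|=a+1}H^b_S(Z_{J'})\ \Longrightarrow\ H_S^{a+b}(D).
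$$
By (a) and $A(d-a-1,1)$, the term $E_1^{a,b}$ vanishes for $b<d-a$. Hence
$H^j_S(D)=0$ for $j<d$, a contradiction. \epf

The last step treats definite algebras, by a variant of Ribet's exact
sequence [R1]. It is the only one in which we use any geometry at a place
of~$S$.

\begin{lemma}
Let $n\geq1$. Then $A(1,n-1)$ and $A(0,n-1)$ imply $A(0,n)$.
\end{lemma}

\pf Let $B$ be totally definite, and write $S=S'\sqcup\{s\}$. Let $B'$ be
obtained from $B$ by making it split at one real place and ramified at~$s$.
For a face $e$ of $[0,1]^{S'}$, let $C_e$ be the Shimura curve of $B'$ with
maximal level at $s$ and level $K_e$ elsewhere. Let $\Gamma_e$ be the space
$Y$ attached to $B$, the level $K_e$ and the set~$\{s\}$. It is a finite
graph. Its set of edges ${\cal E}_e$ is the Shimura set of $B$ with level $I_s$
at $s$. Its set of vertices ${\cal V}_e$ is the union of the Shimura sets with
levels $K_s$ and~$K'_s$. The space $Y$ attached to $S$ is glued from the
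$\Gamma_e\times e$.

By the theorem of Cherednik and Drinfeld (see [Ch], [V]), over the completed
algebraic closure of $F_s$ the curve $C_e$ is a union of Mumford curves, with
dual graph~$\Gamma_e$. This is compatible with changes of level and with
Hecke operators away from~$s$. The Jacobian of $C_e$ is the quotient of the
torus $H^1(\Gamma_e,\Z)\otimes{\bf G}_m$ by the lattice $H_1(\Gamma_e,\Z)$.
Its $p$-torsion gives an exact sequence
$$
0\to H^1(\Gamma_e,k)\to H^1(C_e,k)\to H_1(\Gamma_e,k)(-1)\to0,
$$
whether or not $s$ divides~$p$. The groups $H^0(C_e,k)=H^0(\Gamma_e,k)$ are
Eisenstein, and so are their duals $H^2(C_e,k)$ and $H_0(\Gamma_e,k)$. We
compute $H_1(\Gamma_e,k)$ by cellular chains and forget the twist. This gives
exact sequences
$$
0\to H^1(\Gamma_e,k)_\m\to H^1(C_e,k)_\m\to H^0({\cal E}_e,k)_\m\to
H^0({\cal V}_e,k)_\m\to0 .
$$
They commute with pull back as $e$ varies, because the maps between the
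$\Gamma_e$ are coverings. Summing over the faces of each dimension, we get an
exact sequence of four complexes. By (\ref{ss}), the second has no
cohomology in degrees $<n-1$ because of $A(1,n-1)$, and the same holds for the
third and fourth because of $A(0,n-1)$. So it holds for the first. The
cohomology of the first in degree $j-1$ is $H^j(Y,k)_\m$, which therefore
vanishes for $j<n$. \epf

\noindent{\bf Proof of Theorem~1.} We know $A(0,0)$ and $A(1,0)$. Using
Lemmas~6 and~4 in turn, we obtain $A(0,1)$, $A(1,1)$, $A(0,2)$, $A(1,2)$, and
so on. Now let $d\geq2$, and suppose that $A(d',n)$ holds for all $d'<d$ and
all~$n$. Lemma~5 gives $A(d,0)$, and then Lemma~4 gives $A(d,n)$ for all~$n$.
We conclude by Lemma~1. \epf

\noindent{\bf Remarks.}
\begin{enumerate}
\item Nothing is lost by starting from a Galois representation, since every
system of Hecke eigenvalues in $H^*(Y,k)$ has a totally odd semisimple one.
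By (\ref{ss}) it is enough to see this for $X_K$. For $B=M_2(F)$ it is [CT,
\S2.2]. In the proper case, a system that occurs only in degree $d$ lifts to
characteristic zero. Otherwise it, or its dual, occurs below degree $d$, hence
on some $Z_{J'}$ as in the proof of Lemma~5, and one uses induction.

\item Some hypothesis on $\rb$ is needed, as $H^0$ shows. We have not
determined the Eisenstein part of the cohomology. Nor have we treated $p=2$,
where complex conjugation can be scalar, or fields with a complex place, as in
[EK, \S3], where there is no variety to reduce.
\end{enumerate}

\section{Old forms and Hasse invariants}

For $S'\subset S$ let $X_0(S')$ be the variety with Iwahori level at the places
of $S'$ and level $K$ elsewhere, and put $M(S')=H^d(X_0(S'),V)_\m$. We identify
the levels $K_s$ and $K'_s$ by means of~$\omega_s$.

\begin{cor}
The degeneracy maps form an exact sequence
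$$
0\to M(\emptyset)^{2^n}\to\bigoplus_{|S'|=1}M(S')^{2^{n-1}}\to\cdots\to
\bigoplus_{|S'|=n-1}M(S')^{2}\to M(S)\to H^{d+n}(Y,V)_\m\to0 .
$$
In particular Ihara's lemma holds: for each $s\in S$ the map
$$
\alpha\colon H^d(X_K,V)_\m^2\longrightarrow H^d(X_0(s),V)_\m
$$
is injective. If $V$ is free over $\cO$, the classes that are old at some place
of $S$ span a direct summand of the $\cO$-module $M(S)$.
\end{cor}

\pf By Theorem~1 for $n=0$, only the row $b=d$ of (\ref{ss}) survives
localisation. By Theorem~1 for $S$, this row is exact except at its end, where
its cohomology is $H^{d+n}(Y,V)_\m$. That module is free if $V$ is. \epf

For $V$ free, $H^{d+n}(Y,V)_\m$ is thus a lattice in the quotient of
$M(S)\otimes E$ that is new at every place of $S$, and its reduction is
$H^{d+n}(Y,V/\varpi)_\m$. So every non-Eisenstein system of eigenvalues in
$H^*(Y,V/\varpi)$ comes from a form in characteristic zero, with the same
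coefficients and the same level outside $S$, that is an unramified twist of
Steinberg at all places of~$S$. The obstruction to lifting that is met in
[EK, \S3] does not arise over totally real fields.

Finally let $S$ consist of places above $p$, and let $\varpi V=0$. For $s\in S$,
with residue field $k_s$, the number of points of ${\bf P}^1(k_s)$ is prime
to~$p$. As in [EK] this gives
$$
k[{\bf P}^1(k_s)]=k\oplus\St_s,\qquad
\St_s=\bigotimes_{\tau\colon k_s\to k}\Symm^{p-1}(k^2)^\tau .
$$
By Shapiro's lemma, the second degeneracy map followed by the projection on the
second summand is a map
$$
\beta_s\colon H^d(X_K,V)_\m\longrightarrow H^d(X_K,V\otimes\St_s)_\m .
$$
For $F=\Q$ it is the map $\beta$ of [EK]. The $\beta_s$ commute with each other,
since they are defined at different places. Put
$\St_{S'}=\bigotimes_{s\in S'}\St_s$.

\begin{cor}
Each $\beta_s$ is injective. More precisely the $\beta_s$ form a regular
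sequence, in the sense that their Koszul complex
$$
0\to H^d(X_K,V)_\m\to\bigoplus_{|S'|=1}H^d(X_K,V\otimes\St_{S'})_\m\to\cdots\to
H^d(X_K,V\otimes\St_S)_\m
$$
is exact. The last cokernel is $H^{d+n}(Y,V)_\m$.
\end{cor}

\pf The complex of Corollary~1 is the total complex of an $n$-fold complex. In
the direction $s$, the first degeneracy map is an isomorphism onto the summand
that corresponds to $k\subset k[{\bf P}^1(k_s)]$. It defines an acyclic
subcomplex, and on the quotient the differential in this direction is
$\pm\beta_s$. Dividing out these subcomplexes for each $s$ in turn gives the
Koszul complex. \epf

\noindent{\bf Remark.} It is asked in [EK, \S4] whether Goren's Hasse
invariants of non-parallel weight [G] can be seen in group cohomology. If $p$ is
unramified in $F$, then $\beta_s$ changes the weight exactly as the product of
the partial Hasse invariants above $s$ does. If $p$ is totally split we get one
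map for each of them. Goren's invariants form a regular sequence because their
divisors cross normally, and Corollary~2 is the counterpart of this fact in the
cohomology of the Hilbert modular group.

\section{References}

\bib{BBD} A.~Beilinson, J.~Bernstein, P.~Deligne, {\it Faisceaux pervers},
Ast\'erisque 100 (1982).

\bib{BFG} D.~Blasius, J.~Franke, F.~Grunewald, {\it Cohomology of
$S$-arithmetic subgroups in the number field case}, Invent. Math. 116 (1994),
75--93.

\bib{BH} C.~Bushnell, G.~Henniart, {\it The local Langlands conjecture for
$GL(2)$}, Grundlehren 335, Springer, 2006.

\bib{BL} J.-L.~Brylinski, J.-P.~Labesse, {\it Cohomologie d'intersection et
fonctions $L$ de certaines vari\'et\'es de Shimura}, Ann. Sci. \'Ecole Norm.
Sup. 17 (1984), 361--412.

\bib{C} H.~Carayol, {\it Sur la mauvaise r\'eduction des courbes de Shimura},
Compositio Math. 59 (1986), 151--230.

\bib{Ch} I.~Cherednik, {\it Uniformization of algebraic curves by discrete
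arithmetic subgroups of $PGL_2(k_w)$ with compact quotients}, Mat. Sbornik 100
(1976), 59--88.

\bib{CT} A.~Caraiani, M.~Tamiozzo, {\it On the \'etale cohomology of Hilbert
modular varieties with torsion coefficients}, Compositio Math. 159 (2023);
arXiv:2107.10081.

\bib{CV} F.~Calegari, A.~Venkatesh, {\it A torsion Jacquet--Langlands
correspondence}, Ast\'erisque 409 (2019).

\bib{D} M.~Dimitrov, {\it On Ihara's lemma for Hilbert modular varieties},
Compositio Math. 145 (2009), 1114--1146.

\bib{DT} F.~Diamond, R.~Taylor, {\it Non-optimal levels of mod $l$ modular
representations}, Invent. Math. 115 (1994), 435--462.

\bib{EK} B.~Edixhoven, C.~Khare, {\it Hasse invariant and group cohomology},
Documenta Math. 8 (2003), 43--50.

\bib{G} E.~Goren, {\it Hasse invariants for Hilbert modular varieties}, Israel
J. Math. 122 (2001), 157--174.

\bib{I} Y.~Ihara, {\it On modular curves over finite fields}, in Discrete
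subgroups of Lie groups and applications to moduli, Oxford Univ. Press, 1975,
161--202.

\bib{LS} K.-W.~Lan, B.~Stroh, {\it Nearby cycles of automorphic \'etale
sheaves}, Compositio Math. 154 (2018), 80--119.

\bib{Mi} G.~Micolet, {\it A mod $p$ geometric Jacquet--Langlands relation for
quaternionic Shimura varieties at ramified primes}, arXiv:2505.12488.

\bib{MS} J.~Manning, J.~Shotton, {\it Ihara's lemma for Shimura curves over
totally real fields via patching}, Math. Ann. 379 (2021), 187--234.

\bib{N} J.~Nekov\'a\v{r}, {\it Eichler--Shimura relations and semisimplicity of
\'etale cohomology of quaternionic Shimura varieties}, Ann. Sci. \'Ecole Norm.
Sup. 51 (2018), 1179--1252.

\bib{R} K.~Ribet, {\it Congruence relations between modular forms}, Proc. ICM
(Warsaw, 1983), PWN, 1984, 503--514.

\bib{R1} K.~Ribet, {\it On modular representations of ${\rm Gal}(\Qb/\Q)$
arising from modular forms}, Invent. Math. 100 (1990), 431--476.

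\bib{Re} H.~Reimann, {\it The semi-simple zeta function of quaternionic Shimura
varieties}, Lecture Notes in Math. 1657, Springer, 1997.

\bib{S} J-P.~Serre, {\it Le probl\`eme des groupes de congruence pour $SL_2$},
Annals of Math. 92 (1970), 489--527.

\bib{Sk} C.~Skinner, {\it A note on the $p$-adic Galois representations
attached to Hilbert modular forms}, Documenta Math. 14 (2009), 241--258.

\bib{TX} Y.~Tian, L.~Xiao, {\it On Goren--Oort stratification for quaternionic
Shimura varieties}, Compositio Math. 152 (2016), 2134--2220.

\bib{V} Y.~Varshavsky, {\it $p$-adic uniformization of unitary Shimura
varieties II}, J. Differential Geom. 49 (1998), 75--113.

\bib{Y} X.~Yang, {\it On Ihara's lemma for definite unitary groups},
arXiv:2504.07504.

\end{document}
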